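\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=2.7cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Coro}[Thm]{Corollary}
\newtheorem{Prop}[Thm]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Rem}[Thm]{Remark}

\newcommand\Z{\mathbb Z}
\newcommand\n{\mathbf n}
\newcommand\e{\mathbf e}
\newcommand\W{\mathbf W}
\newcommand\E{\mathbf E}
\newcommand\M{\mathbf M}
\newcommand\C{\mathcal C}
\newcommand\one{\mathbf 1}
\newcommand\lr{\leftrightarrow}

\title{A short proof of triviality for Ising and $\varphi^4$ models\\
of effective dimension at least four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
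Panis, extending work of Aizenman and Duminil-Copin, proved that critical reflection positive Ising and $\varphi^4$ models of effective dimension at least four have only Gaussian scaling limits. We give a short proof of this theorem and of the improved tree diagram bound behind it. We root the intersection of two random current clusters at an extreme point and iterate a single second moment estimate. No mixing property, regular scales or control of long edges is needed, and one argument covers every dimension and every Griffiths--Simon measure. In dimensions two and three, the tree diagram bound is improved by a power of the bubble diagram, where an unspecified function was known.
\end{abstract}

\section{Introduction}

\subsection{Motivation}

A scaling limit of a spin system is called \emph{trivial} when it is Gaussian. For the Ising and $\varphi^4$ models, this is decided by Ursell's four-point function $U_4$. Aizenman \cite{Aiz} and Fr\"ohlich \cite{Fro} proved triviality for $d>4$ by bounding $U_4$ by a tree diagram. The same method applies to long-range models whose effective dimension exceeds four \cite{AF}.

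In effective dimension exactly four, the tree diagram does not tend to zero on the relevant scale. Aizenman and Duminil-Copin \cite{AD} improved it by a power of the bubble diagram for nearest-neighbour models on $\Z^4$. Panis \cite{Pan} extended their result to long-range interactions, including the marginal models in dimensions one to three. To our knowledge, these are the only proofs that do not require weak coupling. They show that two random current clusters which meet do so on many scales. This uses a covering lemma, scales on which the two-point function is regular, localised intersection events, and a mixing theorem for currents. For long-range models one must also control the jumps of the currents, and the argument is then adapted to each dimension and to $\varphi^4$.

Our proof avoids these steps. If two clusters meet, they have a rightmost common point. Let $T_r$ be, roughly, the mean number of common points $u$ such that no common point lies more than $r$ to the right of $u$. Then $T_0$ bounds $|U_4|$, and $T_\infty$ is the tree diagram. We show that
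\begin{equation}\label{eq:idea}
T_r\le \theta\,T_{4n}+\text{a small error},\qquad \theta<1,
\end{equation}
as soon as the bubble diagram doubles between the radii $r$ and $n$. To do so, we apply the second moment method to the intersections within distance $n$ of $u$, \emph{on the event} that there is none further than $4n$ to the right. The switching lemma expresses both moments through the same event, seen from a nearby root. Since the root is summed over $\Z^d$, we recover the quantities $T$. No independence between scales has to be proved.

Several ingredients come from earlier work. The bound on $U_4$ by an intersection probability is Aizenman's \cite{Aiz}. From \cite{AD} we take the use of a second moment on scales defined by the growth of the bubble, the conditioning on the cluster of a set, and the sliding-scale infrared bound. Lemma \ref{lem:finite}(c) is an edge version of \cite[Proposition~A.3]{AD}. Decomposing at a last intersection is classical for random walks \cite{Law}, and Lemma \ref{lem:harnack} is modelled on the usual capacity bound for hitting probabilities. The treatment of a finite bubble follows \cite{Sok} and \cite[Appendix~C]{Pan}. The new point is the recursion \eqref{eq:idea}. No result of \cite{AD} or \cite{Pan} is used without proof.

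\subsection{Definitions and statement of the results}

Let $\rho\neq\delta_0$ belong to the Griffiths--Simon (GS) class of Section \ref{sec:GS}, which contains the Ising and $\varphi^4$ single-site measures. For $\beta>0$, let $\langle\cdot\rangle=\langle\cdot\rangle_\beta$ be the limit as $\Lambda\nearrow\Z^d$ of the probability measures proportional to
\[
\exp\Big(\beta\sum_{\{x,y\}\subset\Lambda}J_{x,y}\tau_x\tau_y\Big)\prod_{x\in\Lambda}\mathrm d\rho(\tau_x).
\]
We set $J_{0,0}=0$ and make the following assumptions, the first five being those of \cite{Pan}.
\begin{itemize}
\item \textbf{(A1)--(A4)} $J$ is non-negative, summable, translation invariant and irreducible.
\item \textbf{(A5)} $J$ is reflection positive, in the sense specified in Section \ref{sec:RP}.
\item \textbf{(E)} There are $c>0$ and $0<\alpha\le d/2$ such that, for $p\in[-\pi,\pi]^d$,
\[
\mathcal E(p):=\sum_xJ_{0,x}(1-\cos p\cdot x)\ge c|p|^\alpha .
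\]
\end{itemize}
Condition (E) makes the effective dimension at least $2d/\alpha\ge4$. For $d\ge4$, it holds with $\alpha=2$ for every irreducible $J$. If $J_{0,x}\asymp|x|^{-d-a}$, it holds with $\alpha=a\wedge2$ provided that $a\wedge2\le d/2$. It therefore covers both the marginal and the non-marginal interactions treated in \cite{Pan}.

Let $\beta_c=\beta_c(\rho)$ be the critical point. The susceptibility is finite for $\beta<\beta_c$ and diverges as $\beta\nearrow\beta_c$ \cite{ABF}. Set
\[
G(x):=\frac{\langle\tau_0\tau_x\rangle}{\langle\tau_0^2\rangle},\qquad
\chi_L:=\sum_{x\in\Lambda_L}G(x),\qquad B_L:=\sum_{x\in\Lambda_L}G(x)^2 ,
\]
with $L=\infty$ allowed. For $f$ continuous and supported in $[-r_f,r_f]^d$, where $r_f\ge1$, set
\[
T_{f,L}:=\Sigma_L^{-1/2}\sum_xf(x/L)\tau_x,\qquad
\Sigma_L:=\sum_{x,y\in\Lambda_L}\langle\tau_x\tau_y\rangle .
\]
A scaling limit is a limit of $(T_{f,L})_f$, in the sense of finite-dimensional distributions, along a sequence $L\to\infty$. We allow $\beta\le\beta_c$ to depend on $L$.

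\begin{Thm}[Triviality]\label{thm:main}
Assume \textup{(A1)--(A5)} and \textup{(E)}. There is a sequence $\varepsilon_L\to0$ such that, for all $\beta\le\beta_c$, $L\ge1$, $z\in\mathbb R$ and $f$ as above,
\begin{equation}\label{eq:main}
\Big|\big\langle e^{zT_{f,L}}\big\rangle-e^{z^2\langle T_{f,L}^2\rangle/2}\Big|
\le e^{z^2\langle T_{|f|,L}^2\rangle/2}\,\|f\|_\infty^4\,r_f^{4d}\,z^4\,\varepsilon_L .
\end{equation}
Consequently, every scaling limit is Gaussian. With $c,C>0$ independent of $\rho$, one may take
\begin{enumerate}
\item[(i)] $\varepsilon_L=CL^{-(d-2\alpha)}$ if $\alpha<d/2$;
\item[(ii)] $\varepsilon_L=C(\log L)^{-c}$ if $d=4$ and $L\ge2$.
\end{enumerate}
\end{Thm}

Ursell's four-point function is
\[
U_4(x,y,z,t):=\langle\tau_x\tau_y\tau_z\tau_t\rangle
-\langle\tau_x\tau_y\rangle\langle\tau_z\tau_t\rangle
-\langle\tau_x\tau_z\rangle\langle\tau_y\tau_t\rangle
-\langle\tau_x\tau_t\rangle\langle\tau_y\tau_z\rangle .
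\]

\begin{Thm}[Improved tree diagram bound]\label{thm:tree}
Assume \textup{(A1)--(A5)} and \textup{(E)}. There are $c,C>0$, independent of $\rho$, such that for all $\beta\le\beta_c$, $L\ge1$, and $x,y,z,t$ with $|x-y|\ge L$ and $|z-t|\ge L$,
\[
|U_4(x,y,z,t)|\le\frac{C}{B_L^{\,c}\,\langle\tau_0^2\rangle^2}
\sum_{u\in\Z^d}\langle\tau_u\tau_x\rangle\langle\tau_u\tau_y\rangle\langle\tau_u\tau_z\rangle\langle\tau_u\tau_t\rangle .
\]
\end{Thm}

For $\beta<\beta_c$ and $\sigma>0$, the correlation length of order $\sigma$ and the renormalised coupling constant are
\[
\xi_\sigma:=\Big(\frac1{\chi_\infty}\sum_x|x|^\sigma G(x)\Big)^{1/\sigma},\qquad
g_\sigma:=\frac{\sum_{y,z,t}|U_4(0,y,z,t)|}{\langle\tau_0^2\rangle^2\,\chi_\infty^2\,\xi_\sigma^d}.
\]

\begin{Coro}\label{cor:g}
Under the same assumptions, $g_\sigma\to0$ as $\beta\nearrow\beta_c$, for every $\sigma$ such that $\xi_\sigma$ is finite below $\beta_c$.
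\end{Coro}

\begin{Rem}
Theorem \ref{thm:main} gives Theorems 1.2, 1.3, 1.12 and Corollaries 1.8, 1.14, 8.2 of \cite{Pan}. Theorem \ref{thm:tree} gives its Theorems 1.5, 1.9 and 7.1, and also 1.13 and 8.1 (see Remark \ref{rem:form}). Corollary \ref{cor:g} gives its Corollary 1.11 and Theorem 1.15. We need neither the decay assumption (A6) of \cite{Pan} nor the condition that $L$ be below the sharp length. For $d=2,3$, the power $B_L^{\,c}$ is the improvement left open in \cite[Remark~7.2]{Pan}.
\end{Rem}

\paragraph{Organisation of the paper.}
Sections \ref{sec:GS} and \ref{sec:RP} contain the classical input. Section \ref{sec:RC} computes two moments of the occupation field of a cluster. Section \ref{sec:tree} proves the recursion \eqref{eq:idea} and Theorem \ref{thm:tree}. Section \ref{sec:gauss} proves Theorem \ref{thm:main} and Corollary \ref{cor:g}.

\paragraph{Notations.}
We write $|\cdot|$ for the supremum norm, $|\cdot|_1$ for the $\ell^1$ norm, $\e_i$ for the unit vectors, and $\Lambda_n:=[-n,n]^d\cap\Z^d$. For a measure $\mu$, the integral of $X$ over an event $E$ is $\mu[X;E]$. The constants $c,C$, and those hidden in $\lesssim$, $\asymp$ and $O(1)$, may change from line to line. They do not depend on $\beta$, $\rho$, or any site or scale.

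\section{The Griffiths--Simon class}\label{sec:GS}

\begin{Def}
A measure is of \emph{Ising type} if it is the law of $\sum_{i=1}^NQ_i\sigma_i$, with $Q_i\ge0$, under a ferromagnetic Ising measure with zero field on $\{1,\dots,N\}$. The \emph{GS class} consists of the weak limits $\rho$ of such measures which satisfy $\int e^{|\tau|^a}\mathrm d\rho<\infty$ for some $a>2$.
\end{Def}

The $\varphi^4$ measures belong to this class \cite{SG}. For a measure of Ising type, the model is an Ising model in which each site $v$ is replaced by a block $\mathcal B_v$ of $N$ spins. The coupling between $i\in\mathcal B_u$ and $j\in\mathcal B_v$ is $\beta J_{u,v}Q_iQ_j$ for $u\ne v$.

\begin{Lem}[Approximation]\label{lem:approx}
Assume that $\langle\tau_0^2\rangle<\infty$. There is a sequence of models with single-site measures of Ising type, in boxes increasing to $\Z^d$, whose correlation functions converge to those of $\langle\cdot\rangle$ and whose two-point functions are at most $2\langle\tau_x\tau_y\rangle$.
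\end{Lem}

\begin{proof}
By Griffiths' inequalities, finite-volume correlations increase to their limits, and $\langle\tau_x\tau_y\rangle>0$. By a diagonal argument, it suffices to prove convergence in a fixed box when $\rho_k\to\rho$ with $\rho_k$ of Ising type. This follows if $\limsup_k\int e^{K\tau^2}\mathrm d\rho_k<\infty$ for every $K$.

The variances of the $\rho_k$ are bounded, since the sequence is tight and each kurtosis is at most $3$. By the GHS inequality \cite{GHS}, the function $h^{-2}\log\int e^{h\tau}\mathrm d\rho_k$ is non-increasing in $h>0$, hence at most half the variance. The Laplace transforms therefore converge to that of $\rho$, whose logarithm is $o(h^2)$. Using monotonicity again, for each $\epsilon>0$ we get $\int e^{h\tau}\mathrm d\rho_k\le C_\epsilon e^{\epsilon h^2}$ for all $h$ and all large $k$. It remains to average over a Gaussian $h$.
\end{proof}

When $\beta$ is fixed, we rescale $\tau$ so that $\langle\tau_0^2\rangle=1$. The two-point function is then $G$, with $0<G\le G(0)=1$. The coupling becomes
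\[
\kappa(x):=\beta J_{0,x}\langle\tau_0^2\rangle,\qquad |\kappa|:=\sum_x\kappa(x).
\]
We shall use two classical inequalities for Ising ferromagnets. They pass to the GS class by summing over blocks and applying Lemma \ref{lem:approx}. The first is the Simon--Lieb inequality \cite{Sim,Lie} around one site:
\begin{equation}\label{eq:simon}
G(x)\le(\kappa*G)(x)\qquad(x\ne0).
\end{equation}
The second is \cite[Proposition~12.1]{Aiz}. If $\mathcal G(I)$ is the sum over pairings of $(x_i)_{i\in I}$ of the products of two-point functions, and $I=\{1,\dots,2n\}$, then
\begin{equation}\label{eq:wick}
\big|\langle\tau_{x_1}\cdots\tau_{x_{2n}}\rangle-\mathcal G(I)\big|
\le\frac32\sum_{i<j<k<l}|U_4(x_i,x_j,x_k,x_l)|\;\mathcal G(I\setminus\{i,j,k,l\}).
\end{equation}

\section{Reflection positivity}\label{sec:RP}

We use (A5) through the following three standard properties. They are also what is used under that name in \cite[Propositions~3.2, 3.6 and 3.13]{Pan}.
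\begin{enumerate}
\item[\textbf{(R1)}] \emph{Infrared bound} \cite{FSS,FILS}. For $\beta<\beta_c$, one has $0\le\widehat G(p)\le(\beta\langle\tau_0^2\rangle\mathcal E(p))^{-1}$.
\item[\textbf{(R2)}] \emph{Messager--Miracle-Sol\'e inequalities} \cite{Heg,MMS,Sch}. The function $G$ is invariant under permutations and sign changes of the coordinates. If $x$ has non-negative coordinates and $i\neq j$, then $G(x+\e_i)\le G(x)$, and $G(x+\e_i-\e_j)\le G(x)$ when $x_i\ge x_j\ge1$.
\item[\textbf{(R3)}] \emph{Positivity for site reflections.} Let $\nu$ be $\e_i$ or $\e_i-\e_j$, and let $\Theta$ be the reflection in $\nu^\perp$. The kernel $G(\Theta x-y)$ is positive semi-definite on $\{x:x\cdot\nu\ge0\}$.
\end{enumerate}

\begin{Rem}
The definition of reflection positivity in \cite{Pan} mentions only coordinate planes, but the proofs there also use diagonal planes, both in (R2) and in (R3) (see \cite[Appendix~A]{Pan}). We therefore list them explicitly. Here (R3) serves only for the rate in Theorem \ref{thm:main}(ii), and we do not claim that rate without it. All our other results need only (R1) and (R2), which hold for instance for $J_{0,x}=|x|_1^{-d-a}$.
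\end{Rem}

It follows from (R2) that
\begin{equation}\label{eq:mms}
G(|x|_1\e_1)\le G(x)\le G(|x|\e_1),\qquad\text{and hence}\qquad G(x)\lesssim\frac{\chi_{|x|}}{(1+|x|)^d}.
\end{equation}
For $\beta<\beta_c$ and an integer $n\ge1$, we also have
\begin{equation}\label{eq:fourier}
\chi_n\asymp n^d\int_{|p|\le1/(dn)}\widehat G(p)\,\mathrm dp .
\end{equation}
For the upper bound, test $G$ against $\prod_i\mathrm{sinc}^2(x_i/(2dn))$, whose Fourier transform is $O(n^d)$ and is supported in the domain of integration. For the lower bound, test it against $\prod_i(1-|x_i|/n)_+$, whose Fourier transform is non-negative and is of order $n^d$ on that domain. Correlations are left-continuous in $\beta$, so it is enough to prove the next two results for $\beta<\beta_c$.

\begin{Prop}\label{prop:IR}
There is $A=A(J)\ge1$ such that, for all $\rho$ and $\beta\le\beta_c$, one has $G(x)\le A(1+|x|)^{\alpha-d}$ and $|\kappa|\le A$. In particular,
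\begin{equation}\label{H}\tag{H}
G(x)\le A(1+|x|)^{-d/2}\quad\text{for all }x,\qquad|\kappa|\le A .
\end{equation}
\end{Prop}

\begin{proof}
By (R1) and (E), $\widehat G(p)\lesssim|\kappa|^{-1}|p|^{-\alpha}$. Integrating gives $1=G(0)\lesssim|\kappa|^{-1}$, and \eqref{eq:fourier} gives $\chi_n\lesssim n^\alpha/|\kappa|$. If $|\kappa|\le1/2$, then $\chi_\infty\le2$ by \eqref{eq:simon}. So $\chi_n\lesssim n^\alpha$ in all cases, and we conclude by \eqref{eq:mms}.
\end{proof}

The next result is \cite[Theorem~5.6]{AD} and \cite[Theorem~3.9]{Pan}. We need it only for Theorem \ref{thm:main}(ii).

\begin{Prop}[Sliding-scale infrared bound]\label{prop:slide}
If $d\ge3$, $\beta\le\beta_c$ and $m\ge2n\ge2$, then $\chi_m/m^2\lesssim\chi_n/n^2$.
\end{Prop}

\begin{proof}
Let $\nu$ be as in (R3) and let $p\perp\nu$. Set $F(j):=\sum_{x\cdot\nu=j}e^{ip\cdot x}G(x)$, an even and summable sequence. Apply (R3) to functions $c_{x\cdot\nu}e^{ip\cdot x}$, cut off to a large box in the directions orthogonal to $\nu$, and divide by the volume of the box. In the limit, we find that $(F(i+j))_{i,j\ge0}$ is positive semi-definite. By Hamburger's theorem, $F(j)=\int\lambda^{|j|}\mathrm d\omega(\lambda)$ for a positive measure $\omega$ on $(-1,1)$. Thus
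\[
\widehat G(p+k\nu)=\int\frac{1-\lambda^2}{1-2\lambda\cos k+\lambda^2}\,\mathrm d\omega(\lambda).
\]
For $\lambda\ge0$, the denominator is $(1-\lambda)^2+4\lambda\sin^2(k/2)$. For $\lambda<0$ and $|k|\le\pi/2$, it lies between $1+\lambda^2$ and $2(1+\lambda^2)$. Hence, for $|k|\le|k'|\le\pi/2$,
\[
\tfrac12\,\widehat G(p+k'\nu)\le\widehat G(p+k\nu)\le2(k'/k)^2\,\widehat G(p+k'\nu).
\]
Now let $0<|q|\le|p|\le1/d$. Using this estimate for $\nu=\e_j$, then $\nu=\e_1$, then $\nu=\e_1-\e_j$, we get
\[
\widehat G(q)\lesssim\widehat G(|q|\e_1)\lesssim\frac{|p|^2}{|q|^2}\,\widehat G(|p|_1\e_1)\lesssim\frac{|p|^2}{|q|^2}\,\widehat G(p).
\]
Average over $|q|\le1/(dm)$ and $1/(2dn)\le|p|\le1/(dn)$, and apply \eqref{eq:fourier}.
\end{proof}

\section{Random current representation}\label{sec:RC}

\subsection{Two moments on a finite graph}

Consider an Ising model on a finite set $V$, with couplings $K_p\ge0$ indexed by pairs $p$, and with two-point function $g$. Let $g_D$ be the two-point function of the model restricted to $D\subset V$, extended by zero. By Griffiths' inequality, $g_D$ increases with $D$.

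A \emph{current} $\n$ is a multigraph on $V$ with $\n_p$ edges on the pair $p$. Its \emph{sources} are its vertices of odd degree, and its weight is $w(\n):=\prod_pK_p^{\n_p}/\n_p!$. Let $Z$ be the total weight of the sourceless currents, and let $c(\n)$ be the dimension of the cycle space of $\n$. Define the measure
\[
\W(\n):=Z^{-2}w(\n)2^{c(\n)} .
\]
For a list $I$ of vertices, $\W^I$ is the restriction of $\W$ to the currents whose sources are the vertices appearing an odd number of times in $I$. The same measure for the model on $D$ is $\W_D^I$, taken to be zero if $I\not\subset D$. We write $\E$ for the expectation under the probability measure $\W^\emptyset$.

The number of subgraphs of $\n$ with prescribed sources is either $0$ or $2^{c(\n)}$. This gives the switching lemma \cite{GHS,Aiz}, in the following form. Give each pair of currents the weight $Z^{-2}w(\n_1)w(\n_2)$. If their sources are $I$ and $\emptyset$, then $\n_1+\n_2$ is distributed according to $\W^I$, which has mass $\langle\prod_{i\in I}\sigma_i\rangle$. If their sources are $ik$ and $lj$, it is distributed according to $\one_{i\lr k}\W^{ijkl}$, which has mass $g(i,k)g(l,j)$.

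Under $\W^{ij}$, let $\C$ be the cluster of $i$, which contains $j$. Let $N_p$ be the number of edges of $\C$ on the pair $p$. We use two rules.

\paragraph{Removing an edge.} For any $F\ge0$,
\begin{equation}\label{eq:palm}
\W^{ij}[N_pF(\n)]=K_p\sum_{(k,l)}\W^{ijkl}[F(\n+\delta_p);\,i\lr k],
\end{equation}
where $(k,l)$ runs over the two orientations of $p$. Indeed, $(\n_p+1)w(\n+\delta_p)=K_pw(\n)$, adding the edge multiplies $2^{c(\n)}$ by $1+\one_{k\lr l}$, and $(1+\one_{k\lr l})\one_{i\lr\{k,l\}}=\one_{i\lr k}+\one_{i\lr l}$.

\paragraph{Conditioning on the cluster of a set.} Given $S\subset V$, let $D$ be the set of vertices not connected to $S$. Let $F$ depend on $D$ and the current outside $D$, and let $F'$ depend on the current inside $D$. Since $w(\n)2^{c(\n)}$ factorises over clusters,
\begin{equation}\label{eq:cond}
\W^{II'}[FF';\,I\cap D=\emptyset,\ I'\subset D]=\W^I\big[F\,\W_D^{I'}[F'];\,I\cap D=\emptyset\big].
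\end{equation}
In particular, $\W^{ij}[F'(\C);\,\C\cap S=\emptyset]=\E\big[\W_D^{ij}[F'(\C)]\big]$.

\begin{Lem}\label{lem:finite}
Let $(k,l)$ and $(r,s)$ run over the orientations of $p$ and $q$ in \textup{(b)} and \textup{(c)}. Then
\begin{enumerate}
\item[(a)] $0\le-U_4(i,j,k,l)\le2\,(\W^{ij}\otimes\W^{kl})[\C\cap\C'\ne\emptyset]$;
\item[(b)] $\W^{ij}[N_p]=K_p\sum g(i,k)g(l,j)$;
\item[(c)] $\W^{ij}[N_pN_q]\le\one_{p=q}\W^{ij}[N_p]+K_pK_q\sum\big(g(i,k)g(l,r)g(s,j)+g(i,r)g(s,k)g(l,j)\big)$.
\end{enumerate}
\end{Lem}

\begin{proof}
(a) Under $\W^{ijkl}$, the vertex $i$ is connected either to exactly one of $j,k,l$ or to all three. Hence $-U_4/2$ is the mass of the latter event. By \eqref{eq:cond} with $S=\{i\}$, this mass is $\W^{ij}[g(k,l)-g_{V\setminus\C}(k,l)]$. For fixed $\C$, applying \eqref{eq:cond} with $S=\C$ gives $\W^{kl}[\C'\cap\C=\emptyset]=\E[g_D(k,l)]\le g_{V\setminus\C}(k,l)$.

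(b) Take $F=1$ in \eqref{eq:palm}.

(c) Write $\W^*:=\one_{i\lr k}\W^{ijkl}$, $g:=g(i,k)$ and $g':=g(l,j)$, and define $g_D$ and $g_D'$ likewise. By \eqref{eq:palm} with $F=N_q$, and by (b), it suffices to show that
\begin{equation}\label{eq:sub}
\W^*[\n_q;\,r\lr\{i,j\}]\le g'\,\W^{ik}[N_q]+g\,\W^{lj}[N_q].
\end{equation}
Each of our measures describes a sum of two independent currents, and $\n_q$ is additive. Therefore
\[
\W^*[\n_q]=g'\,\W^{ik}[\n_q]+g\,\W^{lj}[\n_q]-gg'\,\E[\n_q].
\]
By \eqref{eq:cond} with $S=\{r\}$,
\[
\W^*[\n_q;\,r\not\lr\{i,j\}]=\E[\n_qg_Dg_D'],\quad
\W^{ik}[\n_q-N_q]=\E[\n_qg_D],\quad
\W^{lj}[\n_q-N_q]=\E[\n_qg_D'].
\]
The right side of \eqref{eq:sub} thus exceeds the left side by $\E[\n_q(g-g_D)(g'-g_D')]\ge0$.
\end{proof}

\subsection{The occupation field}

For the rest of this section, and in Proposition \ref{prop:key}, we assume only (A1)--(A4) and \eqref{H}. Constants depend only on $d$ and $A$. The next proposition contains all that we need from random currents. For $S\subset\Z^d$, set
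\[
\Delta_S(u,v):=\sum_{s\in S}G(u-s)G(s-v).
\]

\begin{Prop}\label{prop:occ}
One has $\kappa*G\lesssim G$. Moreover, there are measures $\M^{ab}$ of mass $G(a-b)$ on functions $\ell:\Z^d\to\{0,1,2,\dots\}$ with the following properties. The support $\C$ of $\ell$ has the same distribution under $\M^{ab}$ and $\M^{ba}$, and
\begin{equation}\label{M0}
|U_4(x,y,z,t)|\le2\,(\M^{xy}\otimes\M^{zt})[\C\cap\C'\ne\emptyset].
\end{equation}
For a fixed $x$, set
\[
\mu_v=\mu_v^x:=\M^{vx}+\sum_k\kappa(v-k)\M^{kx},\qquad\mu_v(S):=\mu_v[\C\cap S=\emptyset].
\]
Then $\mu_v$ has mass $\asymp G(v-x)$, and for all $u,v,v'\in\Z^d$ and $S\subset\Z^d$,
\begin{align}
\mu_u[\ell(v);\,\C\cap S=\emptyset]&\lesssim G(u-v)\mu_v(S),\label{M1}\\
\mu_u[\ell(v);\,\C\cap S=\emptyset]&\ge G(u-v)\mu_v(S)-C\,G(v-x)\Delta_S(u,v),\label{M2}\\
\mu_u[\ell(v)\ell(v');\,\C\cap S=\emptyset]&\lesssim G(v-v')\big(G(u-v)\mu_{v'}(S)+G(u-v')\mu_v(S)\big).\label{M3}
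\end{align}
\end{Prop}

\begin{proof}
Consider the $n$-th model of Lemma \ref{lem:approx}, with two-point function $G_n\le2G$. Let $\M_n^{ab}:=\sum Q_iQ_j\W^{ij}$, where $i\in\mathcal B_a$ and $j\in\mathcal B_b$. Let $N(v)$ be the number of edges of the cluster of the sources with exactly one endpoint in $\mathcal B_v$, and set $\ell(v):=N(v)+\one_{v=a}$. The support $\C$ of $\ell$ is the set of blocks met by that cluster. So Lemma \ref{lem:finite}(a) gives \eqref{M0} for $\M_n$.

Let $S$ be finite, and let $D$ be the set of vertices not connected to a block of $S$. Set $G_D(a,b):=\sum Q_iQ_jg_D(i,j)\le G_n(a,b)$, and regard $G_D$ and $\kappa$ as matrices. By \eqref{eq:cond}, $\M_n^{ab}[\C\cap S=\emptyset]=\E[G_D(a,b)]$. Applying Lemma \ref{lem:finite} inside $D$ gives
\begin{equation}\label{eq:raw1}
\M_n^{ab}[\ell(v);\,\C\cap S=\emptyset]=\E\big[(\mathrm{Id}+G_D\kappa)(a,v)\,G_D(v,b)+G_D(a,v)\,(\kappa G_D)(v,b)\big]
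\end{equation}
and
\begin{multline}\label{eq:raw2}
\M_n^{ab}[N(v)N(v');\,\C\cap S=\emptyset]\le\E\Big[\sum_{(k,l)\ni v,v'}\kappa(k-l)G_D(a,k)G_D(l,b)\\
+\sum_{\substack{(k,l)\ni v\\(r,s)\ni v'}}\kappa(k-l)\kappa(r-s)\big(G_D(a,k)G_D(l,r)G_D(s,b)+G_D(a,r)G_D(s,k)G_D(l,b)\big)\Big].
\end{multline}
Here the sums run over ordered pairs of distinct sites containing the indicated ones.

\emph{The bound on $\kappa*G$.} Take $S=\emptyset$ and $v=v'=a$, and let $Y:=\M_n^{ab}[N(a)]$. For large $n$, \eqref{eq:raw1} gives $Y\ge\frac12(\kappa G_n)(a,b)$. In \eqref{eq:raw2}, the first sum equals $Y$. In the second sum, bound by $2$ the factors $G_D$ that do not involve $b$. This gives $\M_n^{ab}[N(a)^2]\lesssim Y+G_n(a,b)$. By the Cauchy--Schwarz inequality, $Y^2\lesssim G_n(a,b)(Y+G_n(a,b))$, so $Y\lesssim G_n(a,b)$. Letting $n\to\infty$ yields $\kappa*G\lesssim G$. In particular, $\kappa\lesssim G$.

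\emph{Upper bounds.} In \eqref{eq:raw1} and \eqref{eq:raw2}, take $b=x$ and replace by $2G$ each factor $G_D$ that does not involve $x$. A factor $\kappa$ next to a factor $G$ is absorbed by $\kappa*G\lesssim G$. The remaining factors add up to $\E[(G_D+\kappa G_D)(v,x)]$, or to the same expression at $v'$. These are $\mu_v(S)$ and $\mu_{v'}(S)$ for the $n$-th model. We obtain \eqref{M1} and \eqref{M3} with $\M_n^{ux}$ on the left; the terms of $\ell(v)\ell(v')$ coming from the source are covered by \eqref{M1}. One more convolution with $\kappa$ replaces $\M_n^{ux}$ by $\mu_u$.

\emph{Lower bound.} By \eqref{M1} with $S=\emptyset$,
\[
\E[(G_n-G_D)(a,k)]=\M_n^{ak}[\C\cap S\neq\emptyset]\le\sum_{s\in S}\M_n^{ak}[\ell(s)]\lesssim\Delta_S(a,k).
\]
Replacing $G_D(a,\cdot)$ by $G_n(a,\cdot)$ in \eqref{eq:raw1} therefore costs at most $C\Delta_S(a,v)G(v-b)$. Since $\mathrm{Id}+G\kappa\ge G$ by \eqref{eq:simon}, this gives \eqref{M2} in the limit.

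\emph{Passage to the limit.} By \eqref{M1}, we may extract a subsequence along which every $\M_n^{ab}$ converges weakly to some $\M^{ab}$. The event $\{\C\cap S=\emptyset\}$ is local, and $\ell(v)$ is uniformly integrable by \eqref{M3}. Hence \eqref{M1}--\eqref{M3} hold in the limit for finite $S$, and then for all $S$ by monotone convergence. Finally, \eqref{M1} bounds the mass of $\{u\in\C\cap\C'\}$ by $CG(u-x)G(u-y)G(u-z)G(u-t)$, uniformly in $n$. This is summable by \eqref{H}. So \eqref{M0} passes to the limit, and $\C\cap\C'$ is finite almost everywhere.
\end{proof}

\subsection{A weak Harnack inequality}

For a finite set $\Omega\subset\Z^d$, let $\chi(\Omega):=\max_{h\in\Omega}\sum_{h'\in\Omega}G(h-h')$.

\begin{Lem}\label{lem:harnack}
If $G\ge\lambda>0$ on $\Omega$, then for all $v$, $x$ and $S$,
\begin{equation}\label{eq:WH}
\sum_{h\in\Omega}\mu_{v+h}(S)\lesssim\frac{\chi(\Omega)}\lambda\,\mu_v(S)+\frac1\lambda\sum_{h\in\Omega}G(v+h-x)\Delta_S(v,v+h).
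\end{equation}
In particular, taking $S=\emptyset$,
\begin{equation}\label{eq:WH0}
\sum_{h\in\Omega}G(v+h-x)\lesssim\frac{\chi(\Omega)}\lambda\,G(v-x).
\end{equation}
\end{Lem}

\begin{proof}
Let $P$ be the left side of \eqref{eq:WH} and let $R$ be its last term. Set $X:=\sum_{h\in\Omega}\ell(v+h)/G(h)$. By \eqref{M2} and \eqref{M3},
\[
\mu_v[X;\,\C\cap S=\emptyset]\ge P-CR,\qquad\mu_v[X^2;\,\C\cap S=\emptyset]\le C\chi(\Omega)P/\lambda .
\]
Integrating $1\ge2\epsilon X-\epsilon^2X^2$ with $\epsilon=\lambda/(C\chi(\Omega))$ gives $\mu_v(S)\ge\epsilon(P-2CR)$.
\end{proof}

We apply the lemma to the level sets $\Omega_{n,\lambda}:=\{h\in\Lambda_n:G(h)\ge\lambda\}$, where $n\geq1$ and $0<\lambda\le1$. They enter through the identity
\begin{equation}\label{eq:layer}
\sum_{h\in\Lambda_n}G(h)^2\phi(h)=\int_0^12\lambda\sum_{h\in\Omega_{n,\lambda}}\phi(h)\,\mathrm d\lambda,
\end{equation}
and they satisfy
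\begin{equation}\label{eq:level}
\chi(\Omega_{n,\lambda})\lesssim\min(n^{d/2},1/\lambda),\qquad\int_0^1\chi(\Omega_{n,\lambda})\,\mathrm d\lambda\le2B_{2n}.
\end{equation}
The first bound holds because, by \eqref{H}, $\chi_m\lesssim m^{d/2}$ and $\Omega_{n,\lambda}$ has radius at most $(A/\lambda)^{2/d}$. The second follows by integrating $\chi(\Omega_{n,\lambda})\le\lambda|\Omega_{n,\lambda}|+\sum_{h\in\Omega_{2n,\lambda}}G(h)$.

\begin{Coro}\label{cor:tail}
If $n\ge1$ and $|a-v|\le2n$, then for all $x$,
\[
\sum_{s:\,|s-v|>3n}G(s-a)G(s-v)^2G(s-x)\lesssim n^{-d/2}G(v-x).
\]
\end{Coro}

\begin{proof}
Consider a shell $m<|s-v|\le2m$ with $m\ge3n$. There, $G(s-a)$ and $G(s-v)$ are at most $Cm^{-d/2}$. By \eqref{eq:layer}, \eqref{eq:WH0} and \eqref{eq:level}, the sum of $G(s-v)^2G(s-x)$ over the shell is at most
\[
C\,G(v-x)\int_0^{Cm^{-d/2}}m^{d/2}\,\mathrm d\lambda\lesssim G(v-x).
\]
The shell thus contributes at most $Cm^{-d/2}G(v-x)$. Sum over $m=3n\cdot2^j$, $j\geq0$.
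\end{proof}

\section{The improved tree diagram bound}\label{sec:tree}

Let $H_j:=\{s\in\Z^d:s_1>j\}$. Given $x$ and $z$, write $\mu_v=\mu_v^x$ and $\mu'_v=\mu_v^z$, and define
\[
q_j(a,a')=q_j^{xz}(a,a'):=(\mu_a\otimes\mu'_{a'})[\C\cap\C'\cap H_j=\emptyset],\qquad\Gamma(v):=G(v-x)G(v-z).
\]
The quantity $q_j$ increases with $j$, and $q_j(v,v)\lesssim\Gamma(v)$.

If $\C\cap\C'$ is finite and non-empty, it contains a point $u$ with maximal first coordinate. Hence \eqref{M0} gives
\begin{equation}\label{eq:root}
\begin{split}
|U_4(x,y,z,t)|&\le2\sum_u(\M^{yx}\otimes\M^{tz})[u\in\C\cap\C',\ \C\cap\C'\cap H_{u_1}=\emptyset]\\
&\lesssim\sum_uG(u-y)G(u-t)\,q^{xz}_{u_1}(u,u).
\end{split}
\end{equation}
For the second line, we used $\one_{u\in\C}\le\ell(u)$ and applied \eqref{M1} twice: first to $\C$ with $S=\C'\cap H_{u_1}$, then to $\C'$ with $S=\C\cap H_{u_1}$. In each term of the last sum separately, we may exchange $x$ with $y$, and $z$ with $t$.

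Say that $w:\Z^d\to[0,\infty)$ is \emph{$(L,A')$-regular} if $w(u)\le A'w(v)$ whenever $|u-v|\le L$. The following is our main estimate.

\begin{Prop}[Non-intersection bound]\label{prop:key}
Assume \eqref{H}. There are $c\in(0,1]$ and $C>0$, depending only on $d$, $A$ and $A'$, such that for all $x$, $z$, $L\ge0$, and every $(L,A')$-regular $w$,
\[
\sum_uw(u)\,q_{u_1}(u,u)\le\frac C{B_L^{\,c}}\sum_uw(u)\,\Gamma(u).
\]
\end{Prop}

We shall often use that $B_{2m+1}-B_m\lesssim1$, which follows from \eqref{H}.

\subsection{Proof of Theorem \ref{thm:tree} conditionally on the non-intersection bound}

The weight $G(u-y)G(u-t)$ in \eqref{eq:root} need not be regular near $y$ and $t$, so we truncate it.

\begin{Lem}\label{lem:trunc}
Assume \eqref{H} and \textup{(R2)}. For each $L\ge1$ there are $\gamma>0$ and $m\ge0$ such that $F:=\min(G,\gamma)$ is $(m,C)$-regular, $F(a)=G(a)$ for $|a|\ge L/2$, and $B_m\gtrsim B_L$.
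\end{Lem}

\begin{proof}
Choose an integer $N\in[0,L/2]$ maximising $(1+N)^{3d/4}G(N\e_1)$. Set $\gamma:=G(N\e_1)$ and $m:=\lfloor N/(d(d+2))\rfloor$. By \eqref{eq:mms}, $F(a)=G(a)$ for $|a|\ge N$, and
\[
G(h)\le\gamma\Big(\frac{1+N}{1+|h|}\Big)^{3d/4}\qquad\text{for }|h|\le L/2 .
\]
Summing gives $\chi_N\lesssim\gamma(1+N)^d$ and $B_{L/2}-B_N\lesssim\gamma^2(1+N)^d\lesssim1$. So $B_m\ge B_L-C$. As $B_m\ge1$, this implies $B_m\gtrsim B_L$.

It remains to show that $F(a+h)\lesssim F(a)$ for $|h|\le m$, and we may assume $m\ge1$. If $|a|<(d+2)m$, then $|a|_1\le N$ and $F(a)=\gamma$, so there is nothing to prove. Otherwise, we may assume by symmetry that $a$ has non-negative coordinates and that $a_1\ge(d+2)m$. Consider the box of points $b$ such that
\[
b_1\in[a_1-(d+1)m,\,a_1-dm],\qquad
b_j\in\begin{cases}[a_j-2m,\,a_j-m]&\text{if }a_j\ge2m,\\ [0,m]&\text{if }a_j<2m,\end{cases}\quad(j\ge2).
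\]
For such $b$, transfer the coordinates $b_j$ with $a_j<2m$ to the first coordinate, which is at least $m$. By (R2), this does not increase $G$. It produces a point $b'$ with $0\le b'_j\le|a_j+h_j|$ for all $j$. Hence $G(b)\ge G(a+h)$.

Write the box as $a+\Omega$. Then $\Omega\subset\Lambda_{(d+1)m}$, so $G\ge\gamma$ on $\Omega$ by \eqref{eq:mms}. Also $\chi(\Omega)\le\chi_N\lesssim\gamma m^d$. By \eqref{eq:WH0} with $x=0$,
\[
m^dG(a+h)\le\sum_{k\in\Omega}G(a+k)\lesssim m^dG(a).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:tree}]
Every $u$ is at distance at least $L/2$ from one of $x,y$ and from one of $z,t$. By \eqref{eq:root} and the sentence on exchanges after it, $|U_4(x,y,z,t)|$ is at most a constant times
\[
\sum_uF(u-y)F(u-t)\,q^{xz}_{u_1}(u,u)
\]
plus the three sums obtained by exchanging $x$ with $y$ or $z$ with $t$. The weights are $(m,C^2)$-regular. Apply Proposition \ref{prop:key} to each sum, and use $F\le G$ and $B_m\gtrsim B_L$.
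\end{proof}

\begin{Rem}\label{rem:form}
For the GS class, \cite{Pan} writes the tree diagram with $(\kappa*G)(u-y)\,(\kappa*G)(u-t)$ in place of $G(u-y)G(u-t)$. Our form implies that one when $|\kappa|\ge1/2$, which holds whenever the sharp length of \cite{Pan} exceeds $1$. Indeed, we then have $G\lesssim\kappa*G$: use \eqref{eq:simon} away from the origin, and $(\kappa*G)(0)\gtrsim\sum_v\kappa(v)^2\gtrsim1$ at the origin.
\end{Rem}

\subsection{Proof of the non-intersection bound}

Fix $x$, $z$ and an $(L,A')$-regular weight $w$. For integers $r\ge0$, set
\[
T_r:=\sum_uw(u)\,q_{u_1+r}(u,u),\qquad T_\infty:=\sum_uw(u)\,\Gamma(u).
\]
We may assume $T_\infty<\infty$. The sequence $(T_r)$ is non-decreasing, and $T_r\lesssim T_\infty$.

\begin{Lem}[Contraction]\label{lem:contr}
There are $\theta<1$ and $C_0,C>0$ such that, if $r<n\le L$ and $B_n\ge2B_r\ge C_0$, then
\[
T_r\le\theta\,T_{4n}+\frac C{B_n}\,T_\infty .
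\]
\end{Lem}

\begin{proof}
Let $\Omega:=\{h\in\Lambda_n:h_1>r\}$. By \eqref{H}, the sum of $G^2$ over $\{|h|>r,\ |h_1|\le r\}$ is $O(1)$. Since $G$ is even, for $C_0$ large we get
\begin{equation}\label{eq:mass}
\sum_{h\in\Omega}G(h)^2\ge\tfrac12(B_n-B_r)-O(1)\ge\tfrac18B_n .
\end{equation}
For each root $u$, write
\[
X_u:=\sum_{v\in u+\Omega}\ell(v)\ell'(v),\qquad
[\,\cdot\,]_u:=(\mu_u\otimes\mu'_u)[\,\cdot\,;\ \C\cap\C'\cap H_{u_1+4n}=\emptyset].
\]
If the clusters do not meet in $H_{u_1+r}$, then they do not meet in $H_{u_1+4n}$, and $X_u=0$. Hence $q_{u_1+r}(u,u)\le[(1-\epsilon X_u)^2]_u$ for every $\epsilon>0$. Summing over $u$,
\begin{equation}\label{eq:square}
T_r\le T_{4n}-2\epsilon\sum_uw(u)[X_u]_u+\epsilon^2\sum_uw(u)[X_u^2]_u .
\end{equation}

\paragraph{First moment.}
Let $v=u+h$ with $h\in\Omega$, and let $H:=H_{u_1+4n}$. Apply \eqref{M2} to $\C$ with $S=\C'\cap H$, and then to $\C'$ with $S=\C\cap H$. This gives
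\[
[\ell(v)\ell'(v)]_u\ge G(h)^2q_{u_1+4n}(v,v)-CR,
\]
where
\[
R:=\sum_{s\in H}G(u-s)G(s-v)\Big(G(v-x)\,\mu'_u[\ell'(v)\ell'(s)]+G(h)G(v-z)\,\mu_v[\ell(s)]\Big).
\]
By \eqref{M1} and \eqref{M3} with $S=\emptyset$,
\begin{align*}
\mu_v[\ell(s)]&\lesssim G(v-s)G(s-x),\\
\mu'_u[\ell'(v)\ell'(s)]&\lesssim G(h)G(v-s)G(s-z)+G(u-s)G(s-v)G(v-z).
\end{align*}
Every $s\in H$ satisfies $|s-v|>3n$. Corollary \ref{cor:tail} and \eqref{H} therefore give
\[
R\lesssim\Gamma(v)\big(G(h)n^{-d/2}+n^{-d}\big).
\]
The sum of the last bracket over $h\in\Lambda_n$ is $O(1)$. Moreover, $u_1+4n\ge v_1+r$ and $w(u)\asymp w(v)$. Summing over $v$ and $h$, and using \eqref{eq:mass},
\begin{equation}\label{eq:first}
\sum_uw(u)[X_u]_u\ge cB_nT_r-CT_\infty .
\end{equation}

\paragraph{Second moment.}
Apply \eqref{M3} to each cluster in turn, and use the symmetry between $v$ and $v'$:
\[
[X_u^2]_u\lesssim\sum_{v,v'\in u+\Omega}G(v-v')^2\Big(G(u-v')^2q_{u_1+4n}(v,v)+G(u-v)G(u-v')\,q_{u_1+4n}(v,v')\Big).
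\]
Since $u_1<v_1$, we may replace $q_{u_1+4n}$ by $q_{v_1+4n}$. Multiply by $w(u)\lesssim w(v)$ and sum first over $u$. By the Cauchy--Schwarz inequality, the factors containing $u$ sum to at most $B_n$. Thus
\begin{equation}\label{eq:second0}
\sum_uw(u)[X_u^2]_u\lesssim B_n\sum_vw(v)\sum_{k\in\Lambda_{2n}}G(k)^2\big(q_{v_1+4n}(v,v)+q_{v_1+4n}(v,v+k)\big).
\end{equation}

We now bring the two starting points back together. Fix $v$, and write $q:=q_{v_1+4n}$ and $\Omega_\lambda:=\Omega_{2n,\lambda}$. Apply \eqref{eq:WH} to $\C'$ with $S=\C\cap H_{v_1+4n}$, and integrate over $\C$ against $\mu_v$. For $k\in\Lambda_{2n}$, \eqref{M1} and Corollary \ref{cor:tail} give
\[
\mu_v[\Delta_S(v,v+k)]\lesssim n^{-d/2}G(v-x).
\]
Using \eqref{eq:WH0} to sum the factors $G(v+k-z)$, we obtain
\[
\sum_{k\in\Omega_\lambda}q(v,v+k)\lesssim\frac{\chi(\Omega_\lambda)}\lambda\Big(q(v,v)+\Gamma(v)\min\big(1,n^{-d/2}/\lambda\big)\Big).
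\]
The minimum with $1$ is allowed because, by \eqref{eq:WH0} alone, the left side is at most $C\chi(\Omega_\lambda)\Gamma(v)/\lambda$. By \eqref{eq:level},
\[
\int_0^1\chi(\Omega_\lambda)\,\mathrm d\lambda\lesssim B_n,\qquad
\int_0^1\chi(\Omega_\lambda)\min\big(1,n^{-d/2}/\lambda\big)\,\mathrm d\lambda\lesssim1 .
\]
So \eqref{eq:layer} yields $\sum_{k\in\Lambda_{2n}}G(k)^2q(v,v+k)\lesssim B_nq(v,v)+\Gamma(v)$. Inserting this in \eqref{eq:second0},
\begin{equation}\label{eq:second}
\sum_uw(u)[X_u^2]_u\lesssim B_n^2T_{4n}+B_nT_\infty .
\end{equation}

\paragraph{Conclusion.}
Take $\epsilon=\eta/B_n$ with $0<\eta\le1$ in \eqref{eq:square}. By \eqref{eq:first} and \eqref{eq:second},
\[
(1+2c\eta)\,T_r\le(1+C\eta^2)\,T_{4n}+CT_\infty/B_n .
\]
Fix $\eta$ so small that $\theta:=(1+C\eta^2)/(1+2c\eta)<1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:key}]
We may assume that $B_L$ is large, since $T_0\lesssim T_\infty$. Let $r_0$ be the least integer with $B_{r_0}\ge B_L^{1/2}$. Given $r_k$, let $n_k$ be the least integer with $B_{n_k}\ge2B_{r_k}$, and set $r_{k+1}:=4n_k$. Then $B_{r_0}\le2B_L^{1/2}$ and $B_{r_{k+1}}\le2B_{r_k}+O(1)\le3B_{r_k}$. Hence $n_k$ exists and is at most $L$ for all $k<K$, with $K\gtrsim\log B_L$. Applying Lemma \ref{lem:contr} $K$ times,
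\[
T_0\le T_{r_0}\lesssim\Big(\theta^K+\frac{B_L^{-1/2}}{1-\theta}\Big)T_\infty\lesssim B_L^{-c}\,T_\infty .\qedhere
\]
\end{proof}

\section{Gaussianity of the scaling limits}\label{sec:gauss}

We use the weak $\ell^2$ norm $\|\phi\|_*:=\sup_E|E|^{-1/2}\sum_{u\in E}|\phi(u)|$, where $E$ ranges over the finite non-empty subsets of $\Z^d$. It is at most $\|\phi\|_2$, and it is finite for $\phi(u)=(1+|u|)^{-d/2}$. Since $|\{|\phi|>\lambda\}|\le\|\phi\|_*^2/\lambda^2$, one has $\sum_u\phi(u)^4\le2\|\phi\|_\infty^2\|\phi\|_*^2$. Set
\[
a_L:=L^{-d}\,\|G*\one_{\Lambda_L}\|_* .
\]
By \eqref{H} and the triangle inequality, $a_L\lesssim1$.

\begin{Prop}\label{prop:smear}
Assume \eqref{H}. For all $r,L\ge1$,
\[
\Sigma_L^{-2}\sum_{x_1,\dots,x_4\in\Lambda_{rL}}|U_4(x_1,x_2,x_3,x_4)|\lesssim r^{4d}\,a_L^2\,B_L^{-c}.
\]
\end{Prop}

\begin{proof}
Let $\phi(u):=e^{-|u|/(rL)}$ and $h:=G*\phi$. Then $G*\one_{\Lambda_{rL}}\le eh$, and $h^2$ is $(L,e^2)$-regular. Sum \eqref{eq:root} over $y$ and $t$, apply Proposition \ref{prop:key} with $w=h^2$, and sum over $x$ and $z$. This gives
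\[
\sum_{x_1,\dots,x_4\in\Lambda_{rL}}|U_4|\lesssim B_L^{-c}\sum_uh(u)^4\lesssim B_L^{-c}\,\|h\|_\infty^2\|h\|_*^2 .
\]
The function $\phi$ is bounded by a positive combination of translates of $\one_{\Lambda_L}$ whose coefficients sum to $O(r^d)$. Hence $\|h\|_*\lesssim r^dL^da_L$ and $\|h\|_\infty\lesssim r^d\|G*\one_{\Lambda_L}\|_\infty$. Finally, cover $\Lambda_{2L}$ by $2^d$ translates of $\Lambda_L$. For every $a$, the Cauchy--Schwarz inequality gives
\[
|\Lambda_L|\sum_{v\in a+\Lambda_L}G(v)\le\Big\langle\sum_{u\in\Lambda_L}\tau_u\sum_{u'\in a+\Lambda_{2L}}\tau_{u'}\Big\rangle\le2^d\,\Sigma_L .
\]
So $\|h\|_\infty\lesssim r^dL^{-d}\Sigma_L$, which concludes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\mathcal S$ be the left side in Proposition \ref{prop:smear}, with $r=r_f$. By \eqref{eq:wick}, for $n\ge2$,
\[
\big|\langle T_{f,L}^{2n}\rangle-(2n-1)!!\,\langle T_{f,L}^2\rangle^n\big|
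\le\frac32\binom{2n}4\|f\|_\infty^4\,\mathcal S\;(2n-5)!!\,\langle T_{|f|,L}^2\rangle^{n-2}.
\]
Odd moments vanish. Multiplying by $z^{2n}/(2n)!$ and summing gives \eqref{eq:main} with
\[
\varepsilon_L=C\sup_{\beta\le\beta_c}a_L^2B_L^{-c}.
\]

\paragraph{Convergence to zero.}
Let $L_n\to\infty$ and $\beta_n\to\beta_*$, with $\beta_n\le\beta_c$. If $\beta_*=\beta_c$ and $B_\infty(\beta_c)=\infty$, then $B_{L_n}(\beta_n)\to\infty$ by left-continuity, and $a_{L_n}$ is bounded. In all other cases, Griffiths' inequalities bound $G$, for large $n$, by a fixed $G_*\in\ell^2(\Z^d)$. Then $a_{L_n}\le L_n^{-d}\|G_**\one_{\Lambda_{L_n}}\|_2$. This tends to zero, as one sees by approximating $G_*$ in $\ell^2$ by finitely supported functions. Hence $\varepsilon_L\to0$.

Covering the support of $f(\cdot/L)$ by translates of $\Lambda_L$ shows that $\langle T_{|f|,L}^2\rangle\lesssim\|f\|_\infty^2r_f^{2d}$. By \eqref{eq:main}, every limit in law of $T_{f,L}$ is therefore Gaussian. Since $T_{f,L}$ is linear in $f$, the same holds for joint limits.

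\paragraph{Proof of (i).}
By Proposition \ref{prop:IR}, $(G*\one_{\Lambda_L})(u)\lesssim L^d(L+|u|)^{\alpha-d}$. Hence $a_L\lesssim L^{\alpha-d/2}$.

\paragraph{Proof of (ii).}
Let $d=4$, and set $\zeta:=\sup_{m\ge L}\chi_m/m^2\lesssim1$. By \eqref{eq:mms}, $(G*\one_{\Lambda_L})(u)\lesssim\zeta L^4(L+|u|)^{-2}$, so $a_L\lesssim\zeta$. Let $b_0:=B_1$ and $b_j:=B_{2^j}-B_{2^{j-1}}$ for $j\geq1$. For $2^k\le L/2$, Proposition \ref{prop:slide} and the Cauchy--Schwarz inequality give
\[
\zeta\lesssim4^{-k}\chi_{2^k}\lesssim\sum_{j\le k}4^{j-k}\,b_j^{1/2}.
\]
Squaring and summing over $k$, Young's inequality yields $\zeta^2\log L\lesssim B_L$. Since $c\le1$, we conclude that $a_L^2B_L^{-c}\lesssim\zeta^{2-2c}(\log L)^{-c}\lesssim(\log L)^{-c}$.
\end{proof}

\begin{Rem}
At a fixed $\beta$, the proof of Gaussianity uses reflection positivity only through \eqref{H}. It applies to every model satisfying (A1)--(A4) and \eqref{H}. In the same way, (i) needs only the bounds of Proposition \ref{prop:IR}, which recovers \cite[Theorem~5.4]{Pan}.
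\end{Rem}

\begin{proof}[Proof of Corollary \ref{cor:g}]
Sum \eqref{eq:root} over $y$ and $t$, apply Proposition \ref{prop:key} with a constant weight and $L\to\infty$, and sum over $z$. This gives
\[
g_\sigma\lesssim B_\infty^{-c}\,\chi_\infty^2\,\xi_\sigma^{-d}.
\]
Let $m:=2^{1/\sigma}\xi_\sigma$. By Markov's inequality and \eqref{H}, $\chi_\infty\le2\chi_m\lesssim(1+m)^{d/2}$. So $m\to\infty$ as $\beta\nearrow\beta_c$, and $\chi_\infty^2\xi_\sigma^{-d}$ stays bounded. If $B_\infty(\beta_c)=\infty$, then $B_\infty(\beta)\to\infty$ and we are done. Otherwise the critical two-point function is in $\ell^2$. Then $\chi_m=o(m^{d/2})$ uniformly in $\beta$, by Griffiths' inequalities and the Cauchy--Schwarz inequality, and $\chi_\infty^2\xi_\sigma^{-d}\to0$.
\end{proof}

\end{document}
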